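# Birch's theorem, with and without shifts, in $O(2^d)$ variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chow proved an asymptotic formula for the number of integer solutions of $|f(x+\boldsymbol\mu)-\tau|<\eta$, where $f$ is a rational form of degree $d$ and $\boldsymbol\mu=(\mu,\dots,\mu)$ is irrational. He assumed Birch's condition $n-\sigma>(d-1)2^d$. We replace this by $n-\sigma>\min(d,17)\,2^{d-1}$. We also treat arbitrary shift vectors, and systems of $R$ forms in a number of variables linear in $R$. The same method proves Birch's theorem for one equation when $n-\sigma>2^{d+1}-4$. The best previous bound was $(d-\sqrt d+O(1))2^d$.

## 1. Introduction

Let $f=(f_1,\dots,f_R)$ be rational forms of degree $d\ge2$ in $n$ variables. Let $\sigma$ be the dimension of the affine variety on which their Jacobian has rank less than $R$. For a form $G$ over any field, let $\rho(G)$ be the codimension of $\{\nabla G=0\}$ in $\mathbb A^n$. Put
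$$\rho=\min_{a\in\mathbb C^R\setminus\{0\}}\rho(a\cdot f).$$
Then $\rho\ge n-\sigma$, with equality if $R=1$. For $\boldsymbol\mu\in\mathbb R^n$, $\tau\in\mathbb R^R$ and $\eta>0$, let $N(P)$ count the $x\in\mathbb Z^n\cap[-P,P]^n$ such that
$$|f_k(x+\boldsymbol\mu)-\tau_k|<\eta\qquad(1\le k\le R).$$
Writing $e(t)=e^{2\pi it}$, the expected formula is
$$N(P)=\big((2\eta)^R\,\mathfrak J+o(1)\big)P^{n-dR},\qquad \mathfrak J=\int_{\mathbb R^R}\int_{[-1,1]^n}e(\gamma\cdot f(t))\,dt\,d\gamma. \tag{1}$$

### Previous results

Chow [Ch] proved (1) when $\boldsymbol\mu=(\mu,\dots,\mu)$ with $\mu$ irrational, the forms $(1,\dots,1)\cdot\nabla f_k$ are linearly independent, and
$$n-\sigma>R(R+1)(d-1)2^{d-1}. \tag{2}$$
He left general shift vectors open. A single quadratic form was treated earlier by Margulis and Mohammadi [MM].

Condition (2) is Birch's condition [Bi] for the equations $f=0$. For one equation it was improved by Browning and Prendiville [BP]. The best bounds for $d\ge5$ are due to Diao and Wurzinger [DW], and have the shape $(d-\sqrt d+O(1))2^d$. For quartic forms Marmon and Vishe [MV] need $n-\sigma\ge30$. For nonsingular cubic forms Hooley [Ho] needs $n\ge9$.

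For systems, Rydin Myerson showed that about $dR2^d+R$ variables suffice for smooth complete intersections when $d\le3$ [RM1, RM2], and for generic systems when $d\ge4$ [RM3]. His thesis [RM4] also treats inequalities. For smooth systems of quadratic equations, Kim and Yeon [KY] need only $n>4R$.

### New results

**Theorem 1.** *Suppose that*
$$\boldsymbol\mu\cdot\nabla(a\cdot f)\notin\mathbb Q[x]\quad\text{for every }a\in\mathbb Q^R\setminus\{0\}, \tag{3}$$
*and that one of the following holds:*

- **(a)** $R=1$ *and* $\rho>d\,2^{d-1}$;
- **(b)** $R=1$, *the shift $\boldsymbol\mu$ is a real multiple of an integer vector, and* $\rho>17\cdot2^{d-1}$;
- **(c)** $R\ge2$ *and* $\rho>2^d\big((R-1)d+\min(d,R+2)\big)$.

*Then (1) holds. If $f=0$ has a nonsingular real solution, then $\mathfrak J>0$.*

Chow's hypotheses imply (3). So for one form his theorem holds as soon as
$$n-\sigma>\min(d,17)\,2^{d-1}.$$

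Condition (3) is necessary. If it fails for $g=a\cdot f$, then linear algebra gives $\boldsymbol\mu=\boldsymbol\mu'+v$ with $\boldsymbol\mu'$ rational and $v\cdot\nabla g=0$. The values $g(x+\boldsymbol\mu)=g(x+\boldsymbol\mu')$ are then discrete, so $N(P)=0$ for suitable $\tau$ and $\eta$.

**Theorem 2.** *Let $f$ have integer coefficients. Suppose that $R=1$ and*
$$n-\sigma>2^{d+1}-4,$$
*or that (c) holds. Then the singular series $\mathfrak S$ converges absolutely, and*
$$\#\{x\in\mathbb Z^n\cap[-P,P]^n: f(x)=0\}=(\mathfrak S\mathfrak J+o(1))P^{n-dR}.$$
*If $f=0$ has nonsingular solutions over $\mathbb R$ and every $\mathbb Q_p$, then $\mathfrak S\mathfrak J>0$.*

For one form, the least admissible values of $n-\sigma$ compare as follows.

| $d$ | 4 | 5 | 6 | 7 | 8 | 10 |
|---|---|---|---|---|---|---|
| With shifts: [Ch] | 49 | 129 | 321 | 769 | 1793 | 9217 |
| With shifts: Theorem 1 | 33 | 81 | 193 | 449 | 1025 | 5121 |
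| Equation: [MV], [DW] | 30 | 101 | 255 | 621 | 1468 | 7675 |
| Equation: Theorem 2 | 29 | 61 | 125 | 253 | 509 | 2045 |

The bound in (c) needs no genericity. It is at most $dR2^d$, and is smaller when $d\ge R+3$. For $(d,R)=(3,2)$ the proof gives $\rho>42$ (see the end of §5). Thus (2) is strictly improved for every $d\ge3$ and every $R$. We claim no new variable bound for $d=2$, or for one nonsingular cubic equation.

### Method

The $q$-analogue of van der Corput's method, used for hypersurfaces by Heath-Brown [HB] and Marmon [Ma], gives strong bounds near fractions whose denominators factor suitably (§2). A second moment argument in the style of Jutila [Ju] shows that almost every frequency is near such a fraction (§3). Applying this at every size of denominator bounds the measure of every level set of the exponential sum. Section 4 adapts the argument to the real lower-order terms created by a shift.

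We also use a form of the repulsion principle of Bentkus–Götze [BG] and Rydin Myerson [RM1], with rational translations. Rydin Myerson has announced a "$p$-adic repulsion" (see [Ye]), and the idea of using non-archimedean repulsion is his.

### Notation

After rescaling $f,\tau,\eta$, we assume that $f$ has integer coefficients. The $f_k$ are linearly independent since $\rho>0$. Put
$$s=\rho/2^d,\qquad c=2-2^{2-d}.$$
We write $|\cdot|$ for the maximum norm, $\|\cdot\|$ for the distance to $\mathbb Z$, $\partial_u=u\cdot\nabla$, and $\Delta_hg(x)=g(x+h)-g(x)$. For $a\in\mathbb Z^R$, the notation $p\nmid a$ means $a\notin p\mathbb Z^R$. The letter $p$ denotes a prime, $P$ is large, and $\varepsilon>0$ is arbitrarily small.

For a real weight $w\in C_c^\infty(\mathbb R^n)$ and a real polynomial $g$, put
$$\Sigma(g)=P^{-n}\sum_{x\in\mathbb Z^n}w(x/P)e(g(x)),$$
$$S(\alpha)=\Sigma\big(\alpha\cdot f(x+\boldsymbol\mu)\big),\qquad S^*(\alpha)=\sup_{\deg g<d}|\Sigma(\alpha\cdot f+g)|.$$
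Thus $|S|\le S^*$, and $S^*$ is $\mathbb Z^R$-periodic.

Implied constants may depend on the fixed data, on $\varepsilon$, and on implied constants in hypotheses. In §2 they are uniform over *bounded families* of weights, meaning families with a common compact support and uniform bounds on each derivative.

Finally, fix an even smooth function $\psi\ge0$ supported in $[-\frac1{10},\frac1{10}]$, with $\widehat\psi\ge0$ and $\widehat\psi(0)=1$.

## 2. Differencing along the factors of a modulus

By semicontinuity of fibre dimension, $\rho(G)\le t$ is a closed condition, defined over $\mathbb Z$, on the coefficients of $G$. The closed subset of $\mathbb P^{R-1}_{\mathbb Z}$ where $\rho(a\cdot f)<\rho$ has empty generic fibre. Hence, for all large $p$,
$$\rho(a\cdot f\bmod p)\ge\rho\qquad\text{whenever }p\nmid a. \tag{4}$$

The next two lemmas are variants of standard estimates; compare [HB] and [BP].

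**Lemma 3.** *Let $p>d$, and let $G$ be a form over $\mathbb F_p$ of degree between $3$ and $d$. If $1\le H\ll p$, then*
$$\sum_{u\in\mathbb Z^n,\ |u|\le H}H^{-\rho(\partial_uG)}\ll H^{n-\rho(G)}.$$

*Proof.* By Euler's identity, the cone $\{(u,x):\nabla\partial_uG(x)=0\}\subset\mathbb A^{2n}$ meets the diagonal in a copy of $\{\nabla G=0\}$. So it has dimension at most $2n-\rho(G)$. Its fibres over $V_t=\{u:\rho(\partial_uG)\le t\}$ have dimension at least $n-t$. Hence $\dim V_t\le n-\rho(G)+t$.

The variety $V_t$ is defined by $O(1)$ equations of degree $O(1)$. So $O(H^{\dim V_t})$ integer vectors with $|u|\le H$ reduce into $V_t$ (see [BP, Lemma 2.5]). Now sum over $t$. ∎

**Lemma 4.** *Let $2\le k\le d$, $1\le Z\le P$ and $1\le B\ll\min(p,Z^2/p)$. Suppose that*
$$g=F/p+\ell+\phi, \tag{5}$$
*where*

- *$F\in\mathbb Z[x]$ has degree at most $k$, and its degree $k$ part reduces to $G$ modulo $p$;*
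- *$\ell\in\mathbb R[x]$ has degree at most $1$;*
- *$\phi\in\mathbb R[x]$ has degree at most $d$, and $\phi\ll P/Z$ on $[-P,P]^n$.*

*Then $\Sigma(g)\ll B^{-\rho(G)/2}$.*

*Proof.* We may assume that $p$ is large and that $r=\rho(G)\ge1$.

A general $\mathbb P^{r-1}\subset\mathbb P^{n-1}$ over $\overline{\mathbb F}_p$ misses the singular locus of $G=0$. By Bertini's theorem it meets the smooth locus transversally. So $G(My)$ is a nonsingular form in $y$ for a general $n\times r$ matrix $M$. The resultant of its partial derivatives is therefore a nonzero polynomial, of degree $O(1)$, in the entries of $M$. Hence there is an *integer* matrix $M$, with entries $O(1)$, for which $G(My)$ is nonsingular modulo $p$.

Fix $\omega\in C_c^\infty(\mathbb R^r)$ with $\omega\ge1_{[-1,1]^r}$. Average $\Sigma(g)$ over the translations $x\mapsto x+My$ with weight $\omega(y/Z)$. This gives
$$\Sigma(g)\ll Z^{-r}\max_{|x|\ll P}\Big|\sum_{y\in\mathbb Z^r}V_x(y/Z)\,e\big(F(x+My)/p+\xi\cdot y\big)\Big|,$$
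where $\xi\in\mathbb R^r$ and
$$V_x(t)=\omega(t)\,w\big((x+ZMt)/P\big)\,e\big(\phi(x+ZMt)\big).$$
On a box of size $O(P)$, the derivatives of $\phi$ of order $m\ge1$ are $\ll(P/Z)P^{-m}\le Z^{-m}$. So the $V_x$ form a bounded family.

By Poisson summation, the sum over $y$ equals
$$(Z/p)^r\sum_{v\in\mathbb Z^r}\widehat{V_x}\big(Z(v/p-\xi)\big)\sum_{y\bmod p}e\Big(\frac{F(x+My)+v\cdot y}{p}\Big).$$
The polynomial in the complete sum has nonsingular leading form $G(My)$, of degree $k$ prime to $p$. By Deligne's theorem [De, Théorème 8.4], that sum has modulus at most $(k-1)^rp^{r/2}$. Therefore
$$\Sigma(g)\ll p^{-r/2}(1+p/Z)^r\ll B^{-r/2}.\qquad∎$$

Given $0\le j\le d-2$ and $B\ge1$, we always write
$$H_i=B^{2^{i-j-1}}\quad(0\le i\le j).$$
Thus $H_{i-1}^2=H_i$, $H_j=B^{1/2}$, and $H_1\cdots H_j=B^{1-2^{-j}}$.

**Proposition 5.** *Let $0\le j\le d-2$, let $B,Z,p$ be as in Lemma 4, and let $p\nmid a$. Let $q_1,\dots,q_j$ be nonzero integers with $q_i\ll P/H_i$, and let $g\in\mathbb R[x]$. Suppose that, uniformly for integer vectors $|u_i|\le H_i$, the polynomial $\Delta_{q_1u_1}\cdots\Delta_{q_ju_j}g$ has the form (5), with $k=d-j$ and $G=\partial_{u_1}\cdots\partial_{u_j}(a\cdot f)$. Then*
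$$\Sigma(g)\ll B^{-\rho/2^{j+1}}.$$

*Proof.* We may assume that $p$ is large. Put $\Phi_0(x)=w(x/P)e(g(x))$, and define
$$\Phi_i(x)=\Phi_{i-1}(x+q_iu_i)\overline{\Phi_{i-1}(x)},\qquad \Sigma_i=P^{-n}\sum_x\Phi_i(x).$$
The weights occurring in the $\Phi_i$ form a bounded family. Average $\Sigma_{i-1}$ over translations by $q_iu$ with $u\in[0,H_i]^n\cap\mathbb Z^n$, and apply Cauchy–Schwarz. This gives
$$|\Sigma_{i-1}|^2\ll H_i^{-n}\sum_{|u_i|\le H_i}|\Sigma_i|.$$

Let $G_i=\partial_{u_1}\cdots\partial_{u_i}(a\cdot f)\bmod p$. We claim that $\Sigma_i\ll H_i^{-\rho(G_i)}$. For $i=j$ this is Lemma 4. If it holds for some $i\ge1$, then Lemma 3 gives
$$|\Sigma_{i-1}|^2\ll H_i^{-\rho(G_{i-1})}=H_{i-1}^{-2\rho(G_{i-1})}.$$
So the claim holds for $i=0$, and (4) finishes the proof. ∎

With $Q=q_1\cdots q_j$, put
$$f_u(x)=Q^{-1}\Delta_{q_1u_1}\cdots\Delta_{q_ju_j}f(x)=\int_{[0,1]^j}\partial_{u_1}\cdots\partial_{u_j}f\Big(x+\sum_i t_iq_iu_i\Big)\,dt. \tag{6}$$
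Each operator $q_i^{-1}\Delta_{q_iu_i}$ preserves $\mathbb Z[x]$, so $f_u$ has integer coefficients. It has degree at most $d-j$, and its degree $d-j$ part is $\partial_{u_1}\cdots\partial_{u_j}f$.

**Corollary 6.** *Let $0\le j\le d-2$ and $1\le B\le P$. Let $q=q_1\cdots q_jp$, where $1\le q_i\ll P/H_i$ and $B\ll p\ll P^2/B$. If $p\nmid a$ and $|\alpha-a/q|\le P^{-d}$, then*
$$\Sigma(\alpha\cdot f)\ll B^{-\rho/2^{j+1}}. \tag{7}$$
*If $j=d-2$, the same bound holds for $S^*(\alpha)$.*

*Proof.* Apply Proposition 5 with $Z=P$. The differences of $a\cdot f/q$ equal $a\cdot f_u/p$. Those of $(\alpha-a/q)\cdot f$ are $O(1)$ on $[-P,P]^n$. If $j=d-2$, the differences of any polynomial of degree less than $d$ have degree at most $1$. ∎

## 3. Covering and packing

**Proposition 7 (covering).** *Let $0\le j\le d-2$ and $1\le B\le P$, and put $Y=P^{d-j-2}B^{2-2^{-j}}$. Then (7) holds for all $\alpha\in[0,1]^R$ outside a set of measure*
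$$O\big(P^{\varepsilon-d}\,Y^{R+1}\big).$$
*If $j=d-2$, the same is true with $S^*(\alpha)$ on the left of (7).*

*Proof.* Put $\Pi=P^2/B$ and $X=P^d/Y$. Choose independently and uniformly integers $q_i\in[P/H_i,2P/H_i]$ and a prime $p\in[\Pi,2\Pi]$. Put $Q=q_1\cdots q_j$ and $q=Qp$, so that $q\asymp X$. With $\psi_R(\alpha)=\prod_k\psi(\alpha_k)$, define
$$\Psi(\alpha)=\mathbb E\ \frac{P^{dR}}{q^R-Q^R}\sum_{a\in\mathbb Z^R,\ p\nmid a}\psi_R\big(P^d(\alpha-a/q)\big).$$
Corollary 6 applies wherever $\Psi(\alpha)\ne0$.

The function $\Psi$ is $\mathbb Z^R$-periodic. Its Fourier coefficient at $m\in\mathbb Z^R$ is
$$\widehat{\psi_R}(m/P^d)\ \mathbb E\ \frac{1_{q\mid m}-p^{-R}\,1_{Q\mid m}}{1-p^{-R}},$$
which equals $1$ at $m=0$. For $m\ne0$, the divisor bound gives
$$\Pr(q\mid m)\ll(P|m|)^\varepsilon/X,\qquad \Pr(Q\mid m)\ll(P|m|)^\varepsilon\,\Pi/X.$$
Also, for every positive integer $h$,
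$$\sum_{m\ne0,\ h\mid m}|m|^\varepsilon\,|\widehat{\psi_R}(m/P^d)|^2\ll P^{d\varepsilon}(P^d/h)^R.$$
In Parseval's identity, bound one factor of each squared probability by the divisor bound, and sum the other using the last estimate. We obtain
$$\int_{[0,1]^R}|\Psi-1|^2\ll P^\varepsilon\Big(\frac{Y^R}{X}+\Pi^{-2R}\cdot\frac{\Pi}{X}\cdot(\Pi Y)^R\Big)\ll P^{\varepsilon-d}\,Y^{R+1}.$$
This bounds the measure of $\{\Psi=0\}$. ∎

The next estimate has no factor $P^\varepsilon$, and its saving grows with $R$.

**Proposition 8 (packing).** *Let $j=d-2$ and $1\le B\le P$. Let $t$ be the number of $i\in\{1,\dots,j\}$ with $P/H_i<B$. There is a constant $C$ such that*
$$\operatorname{meas}\{\alpha\in[0,1]^R:S^*(\alpha)>CB^{-s}\}\ll P^{-dR}B^{(c+t)R}.$$
*We have $t=0$ if $B\le P^{2/3}$.*

*Proof.* Choose distinct primes $r_0\asymp P^2/B$ and $r_i\asymp P/H_i$, the latter for those $1\le i\le j$ with $P/H_i\ge B$. Put $r_i=1$ for the other $i$. Each omitted factor $P/H_i$ is less than $B$, so
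$$m:=r_0r_1\cdots r_j\gg P^dB^{-c-t}.$$

We check that every $a/m\notin\mathbb Z^R$ is a fraction of the kind in Corollary 6. If $r_0\nmid a$, take $p=r_0$ and $q_i=r_i$. Otherwise cancel $r_0$. Some remaining prime $r_l$ does not divide the numerator, and $B\ll r_l\ll P$. Take $p=r_l$, $q_l=1$, and $q_i=r_i$ for $i\ne l$.

Let $g,g'$ have degree less than $d$. Expand $\Sigma(\alpha\cdot f+g)\overline{\Sigma(\alpha'\cdot f+g')}$, writing the summation variables as $x$ and $x+z$. There are $O(P^n)$ relevant $z$. For each of them, the phase in $x$ is $(\alpha-\alpha')\cdot f(x)$ plus terms of lower degree, and the weight lies in a bounded family. By Corollary 6 there is a constant $C$ such that
$$S^*(\alpha)S^*(\alpha')\le C^2B^{-2s}\qquad\text{if }\alpha-\alpha'\in m^{-1}\mathbb Z^R\setminus\mathbb Z^R.$$
So the $m^R$ translates of $\{S^*>CB^{-s}\}$ by $m^{-1}\mathbb Z^R/\mathbb Z^R$ are disjoint in the torus. This set therefore has measure at most $m^{-R}$. ∎

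## 4. Shifts along a rational line

This section is needed only for Theorem 1(b). If we difference fewer than $d-2$ times, we must approximate $\alpha,\alpha\mu,\alpha\mu^2,\dots$ with one factorable denominator. No Diophantine condition on $\mu$ is available, so we adapt the size of the denominator to $\mu$.

For $k\ge2$ put $y_k=\sum_{m=2}^k(m-\frac13)$. For $k\ge3$ put
$$\kappa_k=k+\max(2y_k,\ 4y_{k-1}+1).$$
Thus $\kappa_3=35/3$, and $\kappa_k=(6k^2-7k-1)/3$ for $k\ge4$.

**Proposition 9.** *Let $R=1$ and $\boldsymbol\mu=\mu v$, with $\mu\in\mathbb R$ and $v\in\mathbb Z^n$. Fix $A\ge1$ and $k\ge3$. Then*
$$S(\alpha)\ll P^{-2^ks/3}$$
*for all $\alpha\in[-A,A]$ outside a set of measure $O(P^{\kappa_k-d+\varepsilon})$.*

*Proof.* The statement is trivial unless $\kappa_k<d$, so assume this. Put
$$j=d-k,\qquad B=P^{2/3},\qquad X_0=P^j,\qquad Y_i=P^{k-i-1/3}\quad(0\le i\le k-2),$$
$$Y=\prod_iY_i=P^{y_k},\qquad Y'=Y/Y_0=P^{y_{k-1}}.$$
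Since $\kappa_k<d$,
$$X_0\text{ exceeds }PY'^4\text{ by a fixed positive power of }P. \tag{8}$$
We discard $|\alpha|\le P^{-d}$. At the cost of a factor $\log P$, it then suffices to treat a range $\xi/2<|\alpha|\le\xi$, where $\xi\le A$.

**Step 1: random moduli of a given size.** Put $T_i=P/H_i$ for $1\le i\le j$, so that $T_j=B$, and put $T_{j+1}=B/2$. The $T_i$ decrease, $T_1/T_2=H_1$, and
$$T_1\cdots T_{j+1}=X_0H_1/2\ge X_0.$$
Given $X\in[P,X_0]$, let $h$ be minimal such that $L:=X/(T_2\cdots T_h)\le T_1$. Then $2\le h\le j+1$ and $H_1\le L\le T_1$. In particular $L$ is at least a fixed positive power of $P$.

Choose an odd integer $m$ with probability proportional to $\psi(m/L)$. Independently, choose uniform primes $r_i\in(T_i/2,T_i]$ for $2\le i\le h$. These intervals are disjoint. Put
$$r=r_2\cdots r_h,\qquad q=mr,\qquad\nu(\theta)=\mathbb E\,e(q\theta).$$
The function $\nu$ is real. We need four properties of it:

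1. $\int_0^1\nu(\theta)^2\,d\theta\ll P^\varepsilon/X$.
2. $\nu(\theta)\ge\frac12$ if $|\theta|\le1/X$.
3. $\nu(\theta)\ge-O_K(P^{-K})$ for every $K$, if $|\theta|\le L/(4X)$.
4. $\nu(\theta)\ll P^\varepsilon\big(|\theta|^{1/2}+(P/X)^{1/4}+(X|\theta|)^{-1/2}\big)$ if $0<|\theta|\le\frac12$.

Property 1 holds because each value of $q$ has probability $O(P^\varepsilon/X)$. Property 2 holds because $|q|\le X/10$.

In property 3 we have $|r\theta|\le\frac14$. Poisson summation gives
$$\sum_{m\text{ odd}}\psi(m/L)e(mr\theta)=\frac L2\sum_{l\in\mathbb Z}(-1)^l\,\widehat\psi\big(L(l/2-r\theta)\big).$$
The term $l=0$ is nonnegative, and the other terms are negligible.

For property 4, note that $L,T_2,\dots,T_h$ lie in $[1,P]$ and have product $X$. So we can group the factors of $q$ as $q=q'q''$, with $|q'|\le U$, $|q''|\le V$, $UV=X$ and $U,V\ge(X/P)^{1/2}$. The variables $q'$ and $q''$ are independent, with point masses $O(P^\varepsilon/U)$ and $O(P^\varepsilon/V)$. By Cauchy–Schwarz,
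$$\nu(\theta)^2\ll\frac{P^\varepsilon}{UV}\sum_{|l|\le2V}\min(U,\|l\theta\|^{-1})\ll\frac{P^{2\varepsilon}}{UV}\,(V|\theta|+1)(U+|\theta|^{-1}).$$
This gives property 4.

**Step 2: simultaneous approximation.** Define
$$W(\gamma)=\prod_{i=0}^{k-2}\sum_{a\in\mathbb Z}Y_i\,\psi\big(Y_i(\gamma\mu^i-a)\big)=\sum_{l\in\mathbb Z^{k-1}}z_l\,e(\gamma\beta_l),$$
where $\beta_l=\sum_il_i\mu^i$ and $z_l=\prod_i\widehat\psi(l_i/Y_i)\ge0$. We have
$$z_0=1,\qquad\sum_lz_l\ll Y,\qquad\sum_{|\beta_l|\le1}z_l\ll Y'.$$
The last bound holds because, given the other coordinates of $l$, there are at most three choices of $l_0$.

Fix a small $\delta\in(0,\frac16)$, and take $\varepsilon$ small in terms of $\delta$ and $d$. Put $\Lambda=Y'^2P^\delta$. Call $l$ *low* if $|\beta_l|\le1/\Lambda$, and *high* otherwise. For $X>0$ let
$$D(X)=\sum_{l\text{ low},\ \xi|\beta_l|\le1/X}z_l,\qquad\text{so that }1\le D(X)\ll Y'.$$
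Choose $X\in\{X_0,X_0/2,X_0/4,\dots\}$ to maximise $D(X)X^{1/2-\delta}$, and write $D=D(X)$. Then
$$D\ge(X_0/X)^{1/2-\delta},\qquad D(2^{-i}X)\le2^{i(1/2-\delta)}D\quad(i\ge0). \tag{9}$$
In particular $X\gg X_0/Y'^3$, so $X\ge P$ by (8). We use the random modulus of Step 1 for this $X$, and consider
$$\mathbb E\,W(q\alpha)=\sum_lz_l\,\nu(\alpha\beta_l).$$

The low $l$ with $\xi|\beta_l|\le L/(4X)$ contribute at least $D/2-o(1)$, by properties 2 and 3. For the other low $l$, use property 4 and split $X\xi|\beta_l|$ into dyadic ranges. By (9), their contribution is
$$\begin{aligned}&\ll P^\varepsilon\Big(Y'\Lambda^{-1/2}+Y'(P/X)^{1/4}+\sum_{2^i>L/4}2^{-i/2}D(2^{-i}X)\Big)\\&\ll P^\varepsilon D\Big(P^{-\delta/2}+(PY'^4/X_0)^{1/4}+L^{-\delta}\Big).\end{aligned}$$
This is $o(D)$ by (8). So the low terms total at least $D/3$ for every $\alpha$ in our range.

For the high terms, property 1 and periodicity give
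$$\int_{-A}^A\nu(\alpha\beta)^2\,d\alpha\ll(1+|\beta|^{-1})P^\varepsilon/X.$$
By the triangle inequality, the sum of the high terms has $L^2[-A,A]$-norm
$$\ll P^\varepsilon X^{-1/2}\big(Y+Y'\Lambda^{1/2}\big).$$
Also $D^2X\ge X_0^{1-2\delta}$ by (9). Chebyshev's inequality now shows that $\mathbb E\,W(q\alpha)>0$ outside a set of measure
$$\ll P^\varepsilon\,\frac{Y^2+Y'^4P^\delta}{D^2X}\ll P^{\kappa_k-d+O(\delta)}.$$
For each remaining $\alpha$ there are a modulus $q=mr$ and integers $a_i$ with
$$|q\alpha\mu^i-a_i|\le1/Y_i\qquad(0\le i\le k-2). \tag{10}$$

If $r\mid a_0$, then $\|m\alpha\|\ll L/(XY_0)$ with $0<|m|\le L$. The set of such $\alpha$ has measure
$$\ll L^2/(XY_0)\le1/X\ll Y'^3/X_0,$$
and we discard it too. Since $r$ is squarefree, we may now assume that some prime $p\in\{r_2,\dots,r_h\}$ does not divide $a_0$.

**Step 3: the exponential sum.** Put $q_1=m$. Let $q_2,\dots,q_j$ be the primes $r_i\ne p$ in their original order, followed by $1$'s if necessary. Then
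$$|q_i|\le P/H_i,\qquad q=Qp,\qquad B\ll p\le P,$$
where $Q=q_1\cdots q_j$.

Let $|u_i|\le H_i$. By (6), $f_u\ll BP^k$ on $[-P,P]^n$. So $f_{u,i}=\partial_v^if_u/i!$ is an integer polynomial of degree at most $k-i$, and is $O(BP^{k-i})$ on that box. By Taylor's formula,
$$\Delta_{q_1u_1}\cdots\Delta_{q_ju_j}\big(\alpha f(x+\mu v)\big)=\frac1p\sum_{i=0}^kq\alpha\mu^if_{u,i}=\frac1p\sum_{i=0}^{k-2}a_if_{u,i}+\ell+\phi.$$
Here $\ell$ consists of the terms $i=k-1,k$, and has degree at most $1$. By (10),
$$\phi\ll p^{-1}\sum_iY_i^{-1}BP^{k-i}\ll P/p\quad\text{on }[-P,P]^n.$$
Proposition 5, with $Z=p$ and $a=a_0$, gives $S(\alpha)\ll B^{-\rho/2^{j+1}}=P^{-2^ks/3}$. Since $\delta$ is arbitrary, the proof is complete. ∎

## 5. The level sets of $S$

**Proposition 10.** *Assume (a), (b) or (c), or assume that $R=1$, $\boldsymbol\mu=0$ and $\rho>2^{d+1}-4$. Then $s>cR$. Moreover there is $\delta>0$ such that, for every fixed $A\ge1$ and all $0<\lambda\le1$,*
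$$\operatorname{meas}\{|\alpha|\le A:|S(\alpha)|>\lambda\}\ll P^{-dR}\lambda^{\delta-1}.$$

*Proof.* We have $2^dc=2^{d+1}-4$ and $c\le\min(2,d/2)$. In case (c) we have $s>2R$. So $s>cR$ in every case.

It suffices to bound the set where $|S|>C\lambda$, for a constant $C$ of our choice. Write $\lambda=P^{-sb}$. For $b\le\frac12$, Proposition 8 with $B=P^b$ gives the bound $O(P^{-dR}\lambda^{-cR/s})$.

We shall find constants $s'<s$ and $b_1>dR/s$ such that, uniformly for $\frac12\le b\le b_1$,
$$S(\alpha)\ll P^{-sb}\quad\text{outside a set of measure }O(P^{-dR+s'b+\varepsilon}). \tag{11}$$
This is enough. The factor $P^\varepsilon$ is harmless for $b\ge\frac12$, and for $b>b_1$ we have $1\le P^{-dR}\lambda^{-dR/(sb_1)}$.

For $b\le2$, Proposition 7 with $j=d-2$ and $B=P^{b/2}$ shows that
$$S^*(\alpha)\ll P^{-sb}\quad\text{outside a set of measure }O(P^{-d+(R+1)cb/2+\varepsilon}). \tag{12}$$
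When $R=1$, this proves (11) for $b\le2$ and any $s'\ge c$.

**Case (a).** Take $s'=c$ and $b_1=2$.

**Case (b).** Take $s'=67/8$, which is less than $17/2<s$, and take any $b_1>\max(2,d/s)$. For $2\le b\le8/3$, use Proposition 9 with $k=3$, noting that $\kappa_3\le2s'$. For $2^{k-1}/3\le b\le2^k/3$ with $k\ge4$, use Proposition 9 with that $k$. Here $\kappa_k\le2^{k-1}s'/3$, because $\kappa_4=67/3$ and $\kappa_{k+1}\le2\kappa_k$.

**The case $R=1$, $\boldsymbol\mu=0$.** Take $s'=c$ and $b_1=2^{d-1}$, so that $sb_1=\rho/2>d$. Let $3\le k\le d$ and $2^{k-2}\le b\le2^{k-1}$. Apply Proposition 7 with $j=d-k$ and $B=P^{b/2^{k-1}}$. It gives $S\ll P^{-sb}$ outside a set of measure $O(P^{-d+m+\varepsilon})$, where
$$m=2(k-2)+2^{2-k}(2-2^{k-d})b\le\big(2^{3-k}(k-1)-2^{2-d}\big)b\le cb.$$

**Case (c) with $d\le R+2$.** Here $s>dR$. Take $s'=dR$ and $b_1=1$. Apply Proposition 8 with $B=P^b$, noting that $c+t\le d$.

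**Case (c) with $d\ge R+3$.** Put $E=(R-1)d$, and take $s'=E+R+2$ and $b_1=2$. Since $c\le2$, (12) implies (11) whenever
$$E\le(E+1)b. \tag{13}$$
This covers $b\ge1$.

For $b<1$, let $t$ be as in Proposition 8 with $B=P^b$. If $(t+2)R\le s'$, that proposition gives (11). Otherwise $(t+2)R>s'\ge R^2+3R-1$, so $t\ge R+1$. Hence
$$E<(t+1)R-2\le t^2-3<2^t.$$
By the definition of $t$ we have $P<BH_{j-t+1}=B^{1+2^{-t}}$, that is, $1<(1+2^{-t})b$. So (13) holds. ∎

*Remark.* For $(d,R)=(3,2)$ we have $c=3/2$ and $t\le1$. In place of $s'b$, Proposition 8 gives $5b$ for $b\le1$, and (12) gives $3+9b/4$ for $1\le b\le2$. So we may take $s'=21/4$ and $b_1=2$. Thus $\rho>42$ suffices in this case, here and in both theorems.

Integrating Proposition 10 over the levels gives
$$P^{dR}\int_{|\alpha|\le A,\ |S(\alpha)|\le\lambda}|S(\alpha)|\,d\alpha\ll\lambda^\delta,\qquad P^{dR}\int_{|\alpha|\le A}|S(\alpha)|\,d\alpha\ll1. \tag{14}$$
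It remains only to understand the frequencies at which $|S|$ is bounded below by a constant.

## 6. Proofs of the theorems

**Lemma 11.** *Fix $\lambda>0$. Let $g\in\mathbb R[x]$ have degree at most $d$, and suppose that $|\Sigma(g)|\ge\lambda$. Then there is a positive integer $q\ll_\lambda1$ such that $\|q\theta\|\ll_\lambda P^{-k}$ whenever $\theta$ is the coefficient in $g$ of a monomial of degree $k\ge1$.*

*Proof.* For unweighted sums over an interval in one variable, this is Weyl's theorem in the form of [GT, Proposition 4.3]. We reduce to that case by restricting to lines, as in [Ch, §3].

Let $m\in\{0,\dots,d\}^n$. Average $\Sigma(g)$ over translations by $tm$ with $1\le t\le T$, where $T/P$ is a small constant depending on $\lambda$. This gives an integer vector $y\ll P$ with
$$\Big|\sum_{t\le T}e(g(y+tm))\Big|\gg_\lambda T.$$

Use downward induction on $k$, and let $g_k$ be the degree $k$ part of $g$. The coefficient of $t^k$ in $g(y+tm)$ is $g_k(m)$ plus an integer combination of the coefficients of $g$ of degrees $k'>k$, with multipliers $O(P^{k'-k})$. The one-variable theorem and the inductive hypothesis give $\|q'g_k(m)\|\ll_\lambda P^{-k}$ for some positive integer $q'\ll_\lambda1$. The coefficients of $g_k$ are fixed rational combinations of the values $g_k(m)$, so the induction is complete. ∎

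For a function $w$, put
$$I_w(\gamma)=\int w(t)e(\gamma\cdot f(t))\,dt,\qquad\mathfrak J(w)=\int_{\mathbb R^R}I_w(\gamma)\,d\gamma.$$

**Lemma 12.** *Suppose that $s>cR$. Let $w$ be a smooth weight or the indicator function of a cube $[-a,a]^n$. Then $I_w$ is integrable, and $\mathfrak J(w)$ is monotone in $w$. For the cube it equals $a^{n-dR}\mathfrak J$. If $f$ has a nonsingular real zero, then $\mathfrak J>0$.*

*Proof.* For smooth $w$, put
$$I(\gamma,\xi)=\int w(t)e(\gamma\cdot f(t)+\xi\cdot t)\,dt,\qquad I^*(\gamma)=\sup_\xi|I(\gamma,\xi)|.$$
Riemann sums show that $I^*(\gamma)\le\liminf_{P\to\infty}S^*(P^{-d}\gamma)$. Proposition 8 and Fatou's lemma give $\operatorname{meas}\{I^*>\lambda\}\ll\lambda^{-cR/s}$ for $0<\lambda\le1$. As $I^*$ is bounded, $(I^*)^\theta$ is integrable for some $\theta\in(0,1)$. In particular $I_w$ is integrable.

Now let $\chi$ be the indicator function of a cube, and take $w=1$ on that cube. Then $I_\chi(\gamma)=\int\widehat\chi(\xi)I(\gamma,\xi)\,d\xi$. For $|\xi|\ge C(1+|\gamma|)$ with $C$ large, integration by parts gives $I(\gamma,\xi)\ll|\xi|^{-n-R-1}$. Hence
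$$I_\chi(\gamma)\ll I^*(\gamma)\log^n(2+|\gamma|)+(1+|\gamma|)^{-R-1}.$$
There is a unit vector $u$ with $|\gamma\cdot f(u)|\gg|\gamma|$. Van der Corput's $d$th derivative test for integrals, in the direction $u$, gives $I^*(\gamma)\ll(1+|\gamma|)^{-1/d}$. So the first term above is $O(I^*(\gamma)^\theta)$, and $I_\chi$ is integrable.

By Fourier inversion, the pushforward of $w(t)\,dt$ under $f$ has a continuous density, whose value at $0$ is $\mathfrak J(w)$. Monotonicity follows, and the scaling law is a change of variables. A nonsingular real zero can be scaled into the open unit cube. The implicit function theorem then shows that the density at $0$ is positive. ∎

### Proof of Theorem 1

Fix a smooth weight $w\ge0$, and fix $A$ and $\lambda$. We claim that there is a constant $C$ such that, for large $P$,
$$|\alpha|\le A\ \text{ and }\ |S(\alpha)|\ge\lambda\quad\Longrightarrow\quad|\alpha|\le CP^{-d}. \tag{15}$$

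Otherwise there is a sequence of such $\alpha$ with $P\to\infty$ and $P^d|\alpha|\to\infty$. After passing to a subsequence, the integer $q$ of Lemma 11 is constant and $\alpha\to\alpha_0$. The terms of degrees $d$ and $d-1$ show that
$$q\,\alpha_0\cdot f\in\mathbb Z[x]\qquad\text{and}\qquad q\,\boldsymbol\mu\cdot\nabla(\alpha_0\cdot f)\in\mathbb Z[x].$$
The first condition makes $\alpha_0$ rational. The second then forces $\alpha_0=0$, by (3). So the coefficients of $q\alpha\cdot f$ tend to zero, and by Lemma 11 they are $O(P^{-d})$. Hence $\alpha\ll P^{-d}$, a contradiction. This proves (15).

Define a positive measure on $\mathbb R^R$ by
$$\mathfrak m_P=P^{dR-n}\sum_{x\in\mathbb Z^n}w(x/P)\,\delta_{f(x+\boldsymbol\mu)},$$
where $\delta_y$ is the unit mass at $y$. Let $K$ be a Schwartz function with $\widehat K$ compactly supported. Then
$$\int K\,d\mathfrak m_P=\int\widehat K(P^{-d}\gamma)\,S(P^{-d}\gamma)\,d\gamma.$$
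On bounded sets of $\gamma$, the integrand converges uniformly to $\widehat K(0)I_w(\gamma)$. By (14) and (15), the range $|\gamma|>C$ contributes $O(\lambda^\delta)$. Since $\lambda$ is arbitrary and $I_w$ is integrable,
$$\int K\,d\mathfrak m_P\longrightarrow\mathfrak J(w)\int K(y)\,dy.$$

Choose such a function $K_0\ge0$ that is positive on the closure of the box $\mathcal B=\{y:|y-\tau|<\eta\}$. Apply the last limit to $K_0(y)e(\xi\cdot y)$ for every $\xi$. By Lévy's continuity theorem, $K_0\,\mathfrak m_P$ converges weakly to $\mathfrak J(w)K_0(y)\,dy$. Integrating the bounded, almost everywhere continuous function $1_{\mathcal B}/K_0$ gives
$$\mathfrak m_P(\mathcal B)\longrightarrow(2\eta)^R\,\mathfrak J(w).$$

Finally, choose smooth weights with
$$1_{[-1+\varepsilon,1-\varepsilon]^n}\le w_-\le1_{[-1,1]^n}\le w_+\le1_{[-1-\varepsilon,1+\varepsilon]^n}.$$
By Lemma 12, $\mathfrak J(w_\pm)=\mathfrak J+O(\varepsilon)$. This proves (1). The positivity of $\mathfrak J$ is part of Lemma 12. ∎

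### Proof of Theorem 2

Take $\boldsymbol\mu=0$ and a nonzero smooth weight $w\ge0$. Then
$$P^{dR-n}\sum_{f(x)=0}w(x/P)=P^{dR}\int_{\mathbb R^R/\mathbb Z^R}S(\alpha)\,d\alpha. \tag{16}$$
Let $\mathfrak M(C)$ be the union of the boxes $|\alpha-a/q|\le CP^{-d}$, over $q\le C$ and $a\bmod q$ with $\gcd(a,q)=1$. For fixed $C$ and large $P$ these boxes are disjoint.

Fix $\lambda>0$. By Lemma 11 and the linear independence of the $f_k$, we have $|S|<\lambda$ outside $\mathfrak M(C)$ once $C$ is large. By (14), the complement of $\mathfrak M(C)$ then contributes $O(\lambda^\delta)$ to (16).

Splitting $x$ into residue classes modulo $q$ gives
$$S(a/q+P^{-d}\gamma)\longrightarrow S_{a,q}\,I_w(\gamma),\qquad S_{a,q}=q^{-n}\sum_{x\bmod q}e(a\cdot f(x)/q),$$
uniformly for $|\gamma|\le C$. So the contribution of $\mathfrak M(C)$ to (16) tends to
$$\sum_{q\le C}\ \sum_{\substack{a\bmod q\\ \gcd(a,q)=1}}S_{a,q}\int_{|\gamma|\le C}I_w(\gamma)\,d\gamma.$$

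The same limit formula holds with absolute values throughout. By the second bound in (14), that limit is bounded independently of $C$. Hence the singular series $\mathfrak S=\sum_q\sum_aS_{a,q}$ converges absolutely.

Letting $C\to\infty$ and $\lambda\to0$, we see that (16) tends to $\mathfrak S\,\mathfrak J(w)$. The weights $w_\pm$ then give the stated formula. Since $\mathfrak S$ converges absolutely, it is the absolutely convergent product of the $p$-adic densities. By Hensel's lemma, each density is positive when there is a nonsingular $p$-adic zero (see [Bi, §7]). ∎

## References

[BG] V. Bentkus and F. Götze, *Lattice point problems and distribution of values of quadratic forms*, Ann. of Math. 150 (1999).

[Bi] B. J. Birch, *Forms in many variables*, Proc. Roy. Soc. London Ser. A 265 (1962), 245–263.

[BP] T. D. Browning and S. Prendiville, *Improvements in Birch's theorem on forms in many variables*, J. reine angew. Math. 731 (2017).

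[Ch] S. Chow, *Birch's theorem with shifts*, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 17 (2017), 449–483.

[De] P. Deligne, *La conjecture de Weil. I*, Publ. Math. IHÉS 43 (1974).

[DW] Y. Diao and L. Wurzinger, *Improved bounds in Birch's theorem for forms in many variables*, arXiv:2609.00757.

[GT] B. Green and T. Tao, *The quantitative behaviour of polynomial orbits on nilmanifolds*, Ann. of Math. 175 (2012).

[HB] D. R. Heath-Brown, *The density of rational points on non-singular hypersurfaces*, Proc. Indian Acad. Sci. Math. Sci. 104 (1994).

[Ho] C. Hooley, *On nonary cubic forms*, J. reine angew. Math. 386 (1988).

[Ju] M. Jutila, *Transformations of exponential sums*, Proceedings of the Amalfi Conference on Analytic Number Theory, Salerno, 1992.

[KY] W. Kim and K. Yeon, *On systems of quadratic forms in many variables*, arXiv:2611.40098.

[Ma] O. Marmon, *The density of integral points on hypersurfaces of degree at least four*, Acta Arith. 141 (2010).

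[MM] G. Margulis and A. Mohammadi, *Quantitative version of the Oppenheim conjecture for inhomogeneous quadratic forms*, Duke Math. J. 158 (2011).

[MV] O. Marmon and P. Vishe, *On the Hasse principle for quartic hypersurfaces*, Duke Math. J. 168 (2019).

[RM1] S. L. Rydin Myerson, *Quadratic forms and systems of forms in many variables*, Invent. Math. 213 (2018), 205–235.

[RM2] S. L. Rydin Myerson, *Systems of cubic forms in many variables*, J. reine angew. Math. 757 (2019).

[RM3] S. L. Rydin Myerson, *Systems of forms in many variables*, arXiv:1709.08917.

[RM4] S. L. Rydin Myerson, *Systems of forms in many variables*, DPhil thesis, University of Oxford, 2016.

[Ye] K. Yeon, *On two forms in many variables of different degrees*, arXiv:2609.17864.
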